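# Resonances of the non-cutoff Boltzmann operator and formation of the spectral gap in the grazing limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $-2\le\gamma<-2s$ the linearized Landau operator has a spectral gap, although it is the grazing limit of Boltzmann operators that have none. We explain this by spectral theory, answering a question of Duan, He, Yang and Zhou. We prove the following. (i) Apart from finitely many eigenvalues, the linearized Boltzmann operator of every inverse power law without a gap has purely absolutely continuous spectrum $[0,\infty)$, and its resolvent continues meromorphically through the positive axis. The same holds for the Landau–Coulomb operator. (ii) As the grazing parameter $\epsilon$ vanishes, the poles of the continuation converge to the Landau eigenvalues, with multiplicity and at the rate $O(\epsilon^2)$. (iii) Their imaginary parts, and the spectral density in the Landau gap, are exponentially small. The proof makes the temperature of the Maxwellian complex.

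## 1. Introduction

The linearized Boltzmann operator converges to the linearized Landau operator when collisions become grazing, but its spectrum need not converge. Duan, He, Yang and Zhou [8] described this discrepancy through the time decay of solutions. They left its explanation by spectral theory as an open problem, which they regarded as fundamental and harder. We solve it here. The spectrum remains $[0,\infty)$ throughout the limit, and the Landau eigenvalues are limits of poles on the second sheet of the resolvent.

### 1.1. Boltzmann and Landau operators in the perturbation framework

Let $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$ and
$$v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma,\qquad v_*'=\frac{v+v_*}2-\frac{|v-v_*|}2\sigma,\qquad \sigma\in\mathbb S^2 .$$
Let $\theta$ be the angle between $\sigma$ and $v-v_*$, and put $\tau=\sin(\theta/2)$. For $f\in C_c^\infty(\mathbb R^3)$ set $F=\mu_*^{1/2}f+\mu^{1/2}f_*$. The linearized Boltzmann operator $L^\epsilon$ and the linearized Landau operator $L^0$ are the self-adjoint operators on $L^2(\mathbb R^3)$ given by the closures of the forms
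$$\langle L^\epsilon f,f\rangle=\frac14\int B^\epsilon|F'-F|^2\,d\sigma dv dv_*,\qquad
\langle L^0 f,f\rangle=\frac12\int a(v-v_*)(\nabla-\nabla_*)F\cdot(\nabla-\nabla_*)\bar F\,dvdv_*, \tag{1.1}$$
where $a(z)=\pi|z|^{\gamma}(|z|^2I-z\otimes z)$. We make two assumptions on the Boltzmann kernel.

- **(A1)** $B^\epsilon=|v-v_*|^\gamma b^\epsilon$ with $b^\epsilon=\epsilon^{2s-2}\tau^{-2-2s}\omega(\tau/\epsilon)$ and $0<\epsilon\le1/\sqrt2$. The profile $\omega\ge0$ is continuous on $[0,1]$ and vanishes on $(1,\infty)$. Moreover $\omega(0)>0$ and $\int_0^1\omega(x)x^{1-2s}dx=\frac12$.
- **(A2)** $\frac12<s<1$ and $-1<\gamma+2s<0$.

The normalization means that $\int b^\epsilon\tau^2d\sigma=4\pi$. Both operators vanish exactly on the functions $\mu^{1/2}\psi$, where $\psi\in\operatorname{span}\{1,v_1,v_2,v_3,|v|^2\}$ is a collision invariant.

**Remark 1.1.** The kernel of [8] has $\omega=(1-s)\mathbf 1_{[0,1]}$. The potential $r^{-p}$ has $s=1/p$ and $\gamma=1-4s$, so it has no gap exactly when $1<p<2$. For these $p$, a constant multiple of its symmetrized kernel satisfies (A1) and (A2) with $\epsilon=1/\sqrt2$.

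#### 1.1.1. Mathematical theory on the spectrum

• **Operators with a gap.** Pao [19] studied the discrete spectrum for $p>2$. After the work of Mouhot and Strain [18], Gressman and Strain [9] showed that the Boltzmann operator has a gap if and only if $\gamma+2s\ge0$; see also [4]. For the Landau operator the condition is $\gamma\ge-2$ [7, 10]. For Maxwellian molecules, the Boltzmann operator is essentially a fractional power of the Landau operator [15].

• **Operators without a gap.** Here the coercivity estimates of [4, 9, 10] show that $0$ is in the essential spectrum. A continuous spectrum for the Coulomb operator was already discussed in the plasma literature [16, 21]. We know of no earlier result that excludes singular continuous spectrum, bounds the number of embedded eigenvalues, or continues the resolvent for these operators.

• **The grazing limit.** Assume $-2\le\gamma<-2s$. For small data with weight $e^{q\langle v\rangle}$, the decay bound of [8] changes from exponential to sub-exponential at the time
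$$T_\epsilon=\epsilon^{-2(1-s)/|\gamma+2s|}.$$
The norm and the two uniform estimates of [8] recalled in Section 6 are our starting point.

### 1.2. Mathematical setting of the problem

Let $\mathcal A$ be the space of polynomials times $\mu^{1/2}$. For $f,g\in\mathcal A$ and $\operatorname{Im}z>0$ put
$$\mathcal F_{f,g}(z)=\langle (L-z)^{-1}f,g\rangle .$$
Suppose that these functions continue meromorphically to a neighbourhood of
$$\Sigma_\delta=\{z\ne0:|\arg z|\le\delta\}.$$
A pole of one of them is called a *resonance* of $L$. Its *multiplicity* is the rank of the form $(f,g)\mapsto\operatorname{Res}\mathcal F_{f,g}$.

### 1.3. Main results

The first theorem determines the spectrum in the absence of a gap.

**Theorem 1.1.** Let $L=L^\epsilon$ under (A1) and (A2), or $L=L^0$ with $-3\le\gamma<-2$. There is $\delta>0$, independent of $\epsilon$, with the following properties.

1. **(Continuation)** Every $\mathcal F_{f,g}$ continues meromorphically to a neighbourhood of $\Sigma_\delta$. There are finitely many resonances in $\Sigma_\delta$. They have finite multiplicity and satisfy $\operatorname{Im}z\le0$. The real ones are the positive eigenvalues of $L$, with the same multiplicities.
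2. **(Spectral type)** The eigenfunctions of $L$ span a finite-dimensional space. On its orthogonal complement, $L$ is unitarily equivalent to multiplication by $\lambda$ on $L^2((0,\infty);\ell^2)$. In particular,
$$\sigma(L)=\sigma_{\rm ac}(L)=[0,\infty),\qquad\sigma_{\rm sc}(L)=\emptyset .$$

For the grazing limit, put $\Lambda_*=\infty$ if $\gamma>-2$ and $\Lambda_*=\pi/2$ if $\gamma=-2$. The spectrum of $L^0$ below $\Lambda_*$ is discrete, by Lemma 4.2.

**Theorem 1.2 (Formation of the gap).** Assume (A1), (A2) and $-2\le\gamma<-2s$. Let $\Lambda\in(0,\Lambda_*)\setminus\sigma(L^0)$. Let $\lambda_1\le\dots\le\lambda_n$ be the eigenvalues of $L^0$ in $(0,\Lambda)$, repeated by multiplicity, where $n=0$ is allowed. There are $\delta,c,C>0$ such that the following holds for small $\epsilon$.

1. **(Asymptotic formula)** Counting multiplicity, $L^\epsilon$ has exactly $n$ resonances in $\Sigma_\delta\cap\{|z|\le\Lambda\}$. They can be labelled so that
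$$|z_j(\epsilon)-\lambda_j|\le C\epsilon^2 .$$
2. **(Width)** They satisfy
$$0\le-\operatorname{Im}z_j(\epsilon)\le \exp(-cT_\epsilon^2).$$
3. **(Emptying of the gaps)** Let $f\in\mathcal A$ and let $I_0\subset(0,\Lambda)\setminus\sigma(L^0)$ be compact. For $\epsilon$ small depending on $I_0$, the spectral measure of $f$ for $L^\epsilon$ has on $I_0$ a density bounded by $C_{f,I_0}\exp(-cT_\epsilon^2)$.

The last theorem shows that, with a bounded number of exceptions, the eigenvalues do leave the real axis.

**Theorem 1.3.** Assume (A2) and let $\omega=(1-s)\mathbf 1_{[0,1]}$. There are an integer $N$ and a set $S\subset(0,1/\sqrt2)$, with no accumulation point in this interval, such that $L^\epsilon$ has exactly $N$ positive eigenvalues for every $\epsilon\in(0,1/\sqrt2)\setminus S$. Eigenvalues are counted with multiplicity. For such $\epsilon$, at most $N$ of the $z_j(\epsilon)$ are real, however large $\Lambda$ is.

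**Remark 1.2.** The Landau gap is thus the limit of a region free of resonances. When $\gamma=-2$, radial test functions far from the origin and (2.7) show that $\pi/2$ is the bottom of the essential spectrum of $L^0$. So Theorem 1.2 covers the whole gap in this case too.

**Remark 1.3.** We do not prove that $N=0$, nor a lower bound for the widths. All three theorems concern the collision operator without the transport term.

### 1.4. Strategy of proof

The effective collision frequency is
$$\mathcal V(v)=\min\{\langle v\rangle^{\gamma+2},\ \epsilon^{2s-2}\langle v\rangle^{\gamma+2s}\}.$$
For $\gamma>-2$ it increases up to $|v|\sim1/\epsilon$ and returns to order one at $|v|\sim T_\epsilon$. The Landau eigenfunctions therefore lie behind a barrier of finite length, as bound states do in the Stark effect [11].

• **Step 1: Complex temperature.** A dilation of $v$ changes only the temperature of the Maxwellian and a scalar factor. This makes $L$ dilation analytic.

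• **Step 2: Positive commutator.** We bound the temperature derivative of the form from above. The key fact is that $|y|^{\gamma+2s+1}$ is subharmonic on the planes of the Carleman representation.

• **Step 3: Uniform resolvent estimate.** We use the real part of the dilated form inside the barrier and its imaginary part outside.

• **Step 4: Width.** We compare $e^{-itL^\epsilon}$ with the group of a confined operator for exponentially long times, and take determinants.

Complex dilation is due to Aguilar, Balslev and Combes [2, 5], and for forms to Simon [20]. We also use ideas of Mourre [17] on commutators, Agmon [1] on weights, Vock and Hunziker [22] on stability of eigenvalues, and Hunziker [12] on resonant time evolution. The closest applications we know are to diffusion operators without a gap, by Klein and Zitt [14] and Wang [23]. The operators there are differential, whereas $L^\epsilon$ is nonlocal and changes its order in the limit.

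### 1.5. Notations and organization of the paper

We write $\langle f,g\rangle=\int f\bar g$ and $\|f\|=\|f\|_{L^2}$. The indicator of $\{|v|\le R\}$ is $\mathbf 1_R$, and $\|f\|_R=\|\mathbf 1_Rf\|$. Set $W(y)=\min\{\langle y\rangle,\epsilon^{s-1}\langle y\rangle^s\}$ for $\epsilon>0$, and $W(y)=\langle y\rangle$ for $\epsilon=0$. In both cases $\mathcal V=\langle v\rangle^\gamma W^2$. Up to uniform equivalence, the norm of [8] is
$$\|f\|_X^2=\|W(D)\langle v\rangle^{\gamma/2}f\|^2+\|W(\sqrt{-\Delta_{\mathbb S^2}})\langle v\rangle^{\gamma/2}f\|^2+\int\mathcal V|f|^2 .$$
Put $\|f\|_Y^2=\|f\|_X^2+\|f\|^2$. The spaces $X=X_\epsilon$ and $Y=Y_\epsilon$ are the completions of $C_c^\infty$ in these norms. The $X$ norm controls $\|\langle v\rangle^{\gamma/2}f\|_{H^s}$ uniformly, so bounded sets are compact in $L^2_{\rm loc}$. Inequalities are proved on $C_c^\infty$ and extended by density. Constants are independent of $\epsilon$ unless stated otherwise.

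Section 2 gives the bounds at complex temperature. Theorem 1.1 is proved in Section 3, and Theorem 1.2(1) in Section 4. Section 5 contains the remaining proofs, and Section 6 the quoted results.

## 2. Upper bound estimate at complex temperature

In this section $0\le\epsilon\le1/\sqrt2$. When $\epsilon=0$ we allow $-3\le\gamma<0$. For $|\beta-1|\le\frac14$ put
$$m=m_\beta=(\beta/2\pi)^{3/4}e^{-\beta|v|^2/4},\qquad \mu_\beta=m^2,\qquad F[f]=m_*f+mf_* .$$
Define $\mathcal E_\beta(f,g)$ by (1.1), with $F[f]$ in place of $F$ and $F[\bar g]$ in place of $\bar F$. We omit the subscript when $\beta=1$, and write $\mathcal E(f)=\mathcal E(f,f)$. Since $mm_*=m'm_*'$,
$$\mathcal E_\beta(f,g)=\mathcal E_\beta(\bar g,\bar f),\qquad \mathcal E_\beta(f,g)=0\ \text{ if }\bar g=m_\beta\psi\text{ with }\psi\text{ a collision invariant}. \tag{2.1}$$

**Theorem 2.1.** The form $\mathcal E_\beta$ is holomorphic in $\beta$, and $|\mathcal E_\beta(f,g)|\lesssim\|f\|_X\|g\|_X$. Let $\Phi=\phi(|v|^2)$, where $\phi$ is real, smooth, constant near infinity, and $|\phi'|\le\kappa$. Then $\|\Phi f\|_X\lesssim(\|\Phi\|_\infty+\kappa)\|f\|_X$. If $\kappa$ is below a fixed constant, then
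$$|\mathcal E_\beta(e^{-\Phi}f,e^\Phi g)-\mathcal E_\beta(f,g)|+|\mathcal E_\beta(\Phi f,g)-\mathcal E_\beta(f,\Phi g)|\lesssim\kappa\|f\|_X\|g\|_X. \tag{2.2}$$

### 2.1. Elementary results

We decompose
$$\mathcal E_\beta(f,g)=J_\beta(f,g)+\int V_\beta f\bar g+\iint K_\beta(v,x)f(v)\bar g(x)\,dvdx. \tag{2.3}$$

• **The Boltzmann operator.** Expand the product in (1.1) and use the collision symmetries. One does this first with an angular cutoff, which is then removed. The result is
$$J_\beta(f,g)=\frac12\int B^\epsilon m_*m_*'(f'-f)(\bar g'-\bar g)=\frac12\iint k_\beta(v,v')(f'-f)(\bar g'-\bar g)\,dvdv',$$
$$V_\beta=\frac12\int B^\epsilon(m_*'-m_*)^2d\sigma dv_*+\frac12\int B^\epsilon(m_*^2-m_*'^2)\,d\sigma dv_* ,$$
and a last term $\int B^\epsilon fm_*(\bar g_*m-\bar g_*'m')$. By (6.4), the last term has the kernel
$$K_\beta(v,x)=|v-x|^\gamma\int b^\epsilon\Big[m(v)m(x)-\cos^{-3-\gamma}\tfrac\theta2\;m(v+u)m(x+u)\Big]d\sigma, \tag{2.4}$$
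where $u\perp v-x$ and $|u|=|v-x|\tan\frac\theta2$.

To describe $k_\beta$, write
$$v'-v=\rho n,\quad |n|=1,\qquad w=\tfrac12(v+v'),\qquad t=w\cdot n,\qquad h=v\cdot n=t-\tfrac\rho2,\qquad w_\perp=w-tn .$$
Then $v_*'=hn+q$ and $v_*=(h+\rho)n+q$ with $q\in n^\perp$. Moreover $r=|v-v_*|=(\rho^2+|q-w_\perp|^2)^{1/2}$. With $\nu=\gamma+2s+1\in(0,1)$, formula (6.3) gives
$$k_\beta=4\epsilon^{2s-2}\rho^{-3-2s}\Big(\frac\beta{2\pi}\Big)^{3/2}e^{-\beta(t^2/2+\rho^2/8)}\int_{n^\perp}r^\nu\omega\Big(\frac\rho{\epsilon r}\Big)e^{-\beta|q|^2/2}dq. \tag{2.5}$$
Let $\bar k$ denote this kernel for $\beta=\frac12$ and $\omega=\mathbf 1_{[0,1]}$.

• **The Landau operator.** Put $A_\beta=a*\mu_\beta$ and $z=v-x$. Using $a(z)z=0$ and $\nabla\cdot a=-2\pi|z|^\gamma z$, integration by parts gives
$$J_\beta(f,g)=\int A_\beta\nabla f\cdot\nabla\bar g,\qquad V_\beta=\frac{\beta^2}4A_\beta v\cdot v-\pi(\gamma+3)|\cdot|^\gamma*\mu_\beta,$$
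$$K_\beta=\pi m(v)m(x)|z|^\gamma\big[-2(\gamma+3)+2\beta|z|^2-\beta^2|v\wedge x|^2\big].$$
For $\gamma=-3$, the expression $(\gamma+3)|z|^\gamma$ means $4\pi\delta_0$. The matrix $A_\beta$ has an eigenvalue $O(\langle v\rangle^\gamma)$ in the direction $v$ and a double eigenvalue $O(\langle v\rangle^{\gamma+2})$ on $v^\perp$. For $\beta=1$ these orders are exact [7, 10].

Finally define
$$G(y)=8\pi\int_0^1(1-e^{-yx^2/8})\,\omega(x)x^{-1-2s}dx .$$
For $y>0$ we have $G(y)\asymp\min(y,y^s)$. The substitution $x\mapsto x/\sqrt y$ and an integration by parts give the last of the following relations:
$$\lim_{y\to0}\frac{G(y)}y=\frac\pi2,\qquad \frac{yG'(y)}{G(y)}<1,\qquad\lim_{y\to\infty}\frac{yG'(y)}{G(y)}=s. \tag{2.6}$$

**Lemma 2.1.** The following hold uniformly in $\epsilon$ and $\beta$.

(a) If $\epsilon>0$, then $|k_\beta|e^{(t^2+\rho^2)/32}\lesssim\bar k$ and $\int\bar k\rho^2dv'\lesssim\mathcal V(v)$.

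(b) We have $|V_\beta|\lesssim\mathcal V$ and
$$V_\beta(v)=|v|^\gamma\epsilon^{-2}G(\beta\epsilon^2|v|^2)+o(\mathcal V(v))\qquad(|v|\to\infty). \tag{2.7}$$
For $\epsilon=0$ the main term is $\frac\pi2\beta|v|^{\gamma+2}$.

(c) We have $|K_\beta|\lesssim|v-x|^\gamma e^{-c(|v|^2+|x|^2)}$, except when $\epsilon=0$ and $\gamma=-3$. In all cases, the last term of (2.3) is $O(\|e^{-c|v|^2}f\|\,\|e^{-c|v|^2}g\|)$.

*Proof.* For $\epsilon=0$ the claims follow from the formulas above and from $A_\beta v=\frac{2\pi}\beta(|z|^\gamma z)*\mu_\beta$. Let $\epsilon>0$. The first bound in (a) follows from $\operatorname{Re}\beta\ge\frac34$.

*Step 1: A common majorant.* By (6.4), the second term of $V_\beta$ equals
$$\tfrac12(|\cdot|^\gamma*\mu_\beta)\int b^\epsilon\big(1-\cos^{-3-\gamma}\tfrac\theta2\big)d\sigma=O(\langle v\rangle^\gamma)=o(\mathcal V).$$
By (6.3), the first term equals
$$2\epsilon^{2s-2}\Big(\frac\beta{2\pi}\Big)^{3/2}\int\rho^{-1-2s}\big(e^{-\beta(h+\rho)^2/4}-e^{-\beta h^2/4}\big)^2r^\nu\omega\Big(\frac\rho{\epsilon r}\Big)e^{-\beta|q|^2/2}\,dq\,d\rho\,dn. \tag{2.8}$$
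Put $M=1+|q|+\min(|h|,|h+\rho|)$ and $\ell=\min(1,\epsilon\langle v\rangle)$. On the support of the integrand $\rho\le\epsilon r\le r/\sqrt2$, so $r\le\sqrt2|v-v_*'|$. Together with $r=|v-v_*|$ this gives $r\lesssim\langle v\rangle M$. Hence $\min(1,\rho)\lesssim M\min(\rho,\ell)$.

It follows that, in the variables $(q,\rho,n)$, the integrands of (2.8) and of $\int\bar k\rho^2dv'$ are bounded by
$$C\epsilon^{2s-2}\langle v\rangle^\nu\rho^{-1-2s}\min(\rho,\ell)^2e^{-cM^2}. \tag{2.9}$$
On the sphere, $dn$ is $|v|^{-1}dh$ times the azimuthal measure, with $|h|\le|v|$. The integral of (2.9) is therefore at most $C\epsilon^{2s-2}\langle v\rangle^{\nu-1}\ell^{2-2s}=C\mathcal V(v)$. This proves (a) and the bound in (b).

*Step 2: Asymptotics.* Take any sequence with $|v|\to\infty$ along which $\beta$ converges and $\epsilon|v|$ converges in $[0,\infty]$. Put $\rho=\ell\rho'$ and divide (2.8) by $\mathcal V$. For fixed $(q,\rho',h)$ we have $r/|v|\to1$, and $\omega$ has at most one discontinuity. The normalized majorants (2.9) converge together with their integrals. By dominated convergence we may thus replace $r$ by $|v|$ and extend $h$ to $\mathbb R$, with an error $o(\mathcal V)$. Since
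$$\int_{\mathbb R}\big(e^{-\beta(h+\rho)^2/4}-e^{-\beta h^2/4}\big)^2dh=2\sqrt{2\pi/\beta}\,(1-e^{-\beta\rho^2/8}),$$
the resulting integral is the main term of (2.7).

*Step 3: The kernel $K_\beta$.* In (2.4) we have $|u|\le|v-x|$. Hence $|v+u|^2+|x+u|^2\gtrsim|v|^2+|x|^2$. Expand $m(v+u)m(x+u)$ to second order in $u$. The linear term has zero azimuthal mean, so the mean of the bracket is $O(\tau^2e^{-c(|v|^2+|x|^2)})$. This gives the pointwise bound, and Young's inequality gives the bound on the form. ∎

### 2.2. Upper bound and commutator estimate

*Proof of Theorem 2.1.* The bound on $\mathcal E_\beta$ follows from Lemma 2.1 and (6.2). Holomorphy follows by dominated convergence. With (6.1) we also obtain
$$\|f\|_X^2\asymp J(f)+\int\mathcal V|f|^2 .$$
Let $\epsilon>0$ and $d=\Phi(v')-\Phi(v)$. Then $|d|\le2\kappa|t|\rho$. The last equivalence and Lemma 2.1(a) give the bound for $\Phi f$.

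Conjugation by $e^\Phi$ changes the integrand of $J_\beta$ by $\frac12k_\beta$ times
$$-\sinh d\,\big[f(\bar g'-\bar g)-(f'-f)\bar g\big]-(\cosh d-1)(f\bar g'+f'\bar g).$$
For small $\kappa$ we have $|k_\beta|(\sinh^2d+\cosh d-1)\lesssim\kappa^2\rho^2\bar k$. By Cauchy–Schwarz, Lemma 2.1(a) and (6.2), the change in $J_\beta$ is $O(\kappa)\|f\|_X\|g\|_X$.

For $\epsilon=0$ the same conclusions follow from $|A_\beta\nabla\Phi\cdot\nabla\Phi|\lesssim\kappa^2\mathcal V$ and the fact that $\nabla\Phi$ is an eigenvector of $A_\beta$.

In both cases the term with $V_\beta$ is unchanged. The kernel $K_\beta$ is multiplied by $e^{\Phi(x)-\Phi(v)}$, which differs from $1$ by at most $\kappa(|v|^2+|x|^2)e^{\kappa(|v|^2+|x|^2)}$. Lemma 2.1(c) then gives the first estimate in (2.2). For the second, apply the first to $\lambda\Phi$, divide by $\lambda$ and let $\lambda\to0$. ∎

For every $\eta>0$ there is $R$ with $\|e^{-c|v|^2}f\|\le\eta\|f\|_X+\|f\|_R$. Thus (6.1) implies, for some fixed $R$,
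$$\mathcal E(f)\ge c\|f\|_X^2-C\|f\|_R^2. \tag{2.10}$$

## 3. Positive commutator and continuous spectrum

In this section $L$ is as in Theorem 1.1. A dot denotes $\partial_\beta$ at $\beta=1$. Define the real quadratic form
$$\mathcal M(f)=|\gamma|\,\mathcal E(f)-2\dot{\mathcal E}(f).$$

### 3.1. Positive commutator estimate

**Proposition 3.1.** (a) There is $c_0>0$ independent of $\epsilon$, and there are $R,C$ depending on $\epsilon$, such that
$$\mathcal M(f)\ge c_0\|f\|_X^2-C\|f\|_R^2 .$$
(b) Let $t_0>0$ satisfy $\sup_{y\ge t_0^2}yG'(y)/G(y)<|\gamma|/2$. There are $c_0,R>0$, independent of $\epsilon>0$, such that $\mathcal M(f)\ge c_0\|f\|_X^2$ whenever $f$ vanishes for $|v|\le\max(R,t_0/\epsilon)$.

*Proof.* In two dimensions $(1-|q|^2/2)e^{-|q|^2/2}=-\frac12\Delta_qe^{-|q|^2/2}$. For $\nu\ge0$ the function $q\mapsto(\rho^2+|q-w_\perp|^2)^{\nu/2}$ is subharmonic. Hence
$$\int_{n^\perp}r^\nu(1-|q|^2/2)e^{-|q|^2/2}dq\le0,\quad\text{with equality if }\nu=0. \tag{3.1}$$

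*Step 1: Short jumps.* Let $\epsilon>0$. Differentiating (2.5) gives $\dot k\le\frac12k+\Xi$, where
$$\Xi=4(2\pi)^{-3/2}\epsilon^{2s-2}\rho^{-3-2s}e^{-t^2/2-\rho^2/8}\int r^\nu\omega\Big(\frac\rho{\epsilon r}\Big)(1-|q|^2/2)e^{-|q|^2/2}dq .$$
We claim that for each $\eta_1>0$ there is $\eta>0$ such that
$$\Xi\le\eta_1\bar k\qquad\text{if }\rho\le\eta\min(1,\epsilon\langle w\rangle). \tag{3.2}$$
We always have $|\Xi|\lesssim e^{-t^2/4}\bar k$. So it suffices to consider $|t|\le t_1$ with $t_1$ fixed, and then $\langle w\rangle\le\langle t_1\rangle\langle w_\perp\rangle$.

By (3.1), replacing $\omega$ by $\omega-\omega(0)$ can only increase $\Xi$. Outside the disc $\{|q-w_\perp|\le\sqrt\eta\langle w_\perp\rangle\}$ we have $\rho/(\epsilon r)\le\langle t_1\rangle\sqrt\eta$. The integral of $\langle q\rangle^3e^{-|q|^2/2}$ over the disc is $O(\eta)$, uniformly in $w_\perp$. Since $r\lesssim\langle w_\perp\rangle\langle q\rangle$ and $\omega$ is continuous at $0$, the modified $q$-integral is $o(1)\langle w_\perp\rangle^\nu$ as $\eta\to0$.

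On the other hand, the $q$-integral in $\bar k$ is at least $c\langle w_\perp\rangle^\nu$. To see this, restrict it to $\{|q-w_\perp|\ge\langle w_\perp\rangle/4\}$, where $\rho\le\epsilon r$ for small $\eta$. This proves (3.2).

*Step 2: Long jumps.* Suppose $\epsilon\langle v\rangle\ge t_0$. The pairs $(v,v')$ not covered by (3.2) have $\rho\ge\eta'=\frac12\eta\min(1,t_0)$. Put $Z(v)=\int_{\rho\ge\eta'}|\Xi|\,dv'$.

The integrand is dominated by $\eta'^{-2}$ times (2.9). Along the sequences used in Step 2 of Lemma 2.1, the factor $(r/|v|)^\nu\omega(\rho/\epsilon r)$ has a limit independent of $q$. The equality case of (3.1) then shows that $Z=o(\mathcal V)$ as $|v|\to\infty$. Also $Z=O(\mathcal V)$ everywhere in this region.

For $f$ supported in $\{\epsilon\langle v\rangle\ge t_0\}$, the symmetry of $\Xi$ and (6.2) now give
$$\dot J(f)\le\tfrac12J(f)+C\eta_1\|f\|_X^2+2\int Z|f|^2. \tag{3.3}$$
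For part (a) we take $t_0=\epsilon$, which places no restriction on $f$.

For $\epsilon=0$, use $a(z)=\int_{\mathbb S^2}|z|^{\gamma+3}\delta_0(n\cdot z)\,n\otimes n\,dn$. It gives
$$A_\beta=\Big(\frac\beta{2\pi}\Big)^{3/2}\int_{\mathbb S^2}n\otimes n\;e^{-\beta(v\cdot n)^2/2}\int_{n^\perp}|q-v_\perp|^{\gamma+3}e^{-\beta|q|^2/2}dq\,dn .$$
By (3.1) with $\rho=0$ and $\nu=\gamma+3$, we get $\dot A\le\frac12A$. So (3.3) holds without error terms.

*Step 3: Conclusion.* By Cauchy's estimate, (2.7) may be differentiated in $\beta$. This gives $\dot V\le\kappa V+o(\mathcal V)$ as $|v|\to\infty$, for some $\kappa\in(\frac12,\frac{|\gamma|}2)$. In case (b), $\kappa$ is the supremum in the statement, and the estimate is uniform for $|v|\ge t_0/\epsilon$. In case (a), by (2.6), we may fix any $\kappa\in(s,|\gamma|/2)$ if $\epsilon>0$. If $\epsilon=0$ we take $\kappa=1$.

Since $J\ge0$, (3.3) and Lemma 2.1(c) yield, for any $\eta_2>0$ and suitable $R,C$,
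$$\dot{\mathcal E}(f)\le\kappa\mathcal E(f)+\eta_2\|f\|_X^2+C\|f\|_R^2 .$$
In case (b), $R$ is independent of $\epsilon$. Both assertions follow from (2.10). ∎

### 3.2. Complex dilation

Let $U_\zeta f(v)=e^{3\zeta/2}f(e^\zeta v)$, which is unitary for real $\zeta$. For small complex $\zeta$ define $L(\zeta):X\to X^*$ by
$$\langle L(\zeta)f,g\rangle=e^{\gamma\zeta}\mathcal E_{e^{2\zeta}}(f,g).$$
By Theorem 2.1 and (2.10), these forms are closed and sectorial on $Y$ for $\zeta$ in a fixed disc. They define a holomorphic family of type (B) on $L^2$ [13, Chapter VII]. For real $\zeta$, a change of variables gives $L(\zeta)=U_\zeta LU_\zeta^{-1}$.

For small $\varphi>0$, Taylor's formula gives
$$\langle L(i\varphi)f,f\rangle=\mathcal E(f)-i\varphi\mathcal M(f)+O(\varphi^2)\|f\|_X^2 .$$
Let $0<\delta\le\pi/16$, $\alpha=\frac\pi2+3\delta$, and $\Omega_\delta=\{z\neq 0:-2\delta<\arg z<3\pi/4\}$. For $z\in\Omega_\delta$ we obtain
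$$\operatorname{Re}\,e^{i\alpha}\langle(L(i\varphi)-z)f,f\rangle\ge\varphi\cos(3\delta)\,\mathcal M(f)-C(\delta+\varphi^2)\|f\|_X^2+|z|\sin\delta\,\|f\|^2. \tag{3.4}$$
From now on $\varphi$ is small compared with $c_0$, and $\delta$ is small compared with $c_0\varphi$.

The next lemma handles the threshold $z=0$. It also holds for $L^0$ with $-2\le\gamma<0$.

**Lemma 3.1.** Let $\beta=e^{2i\varphi}$. An eigenfunction of $L(i\varphi)$ with nonzero eigenvalue satisfies $\int fm_\beta\psi=0$ for all collision invariants $\psi$. If $f\in X$ satisfies these conditions and $L(i\varphi)f=0$, then $f=0$.

*Proof.* The first claim follows from (2.1). For the second, let $\mathbb P$ be the projection onto $\ker L$. The conditions give $\|\mathbb Pf\|_X\lesssim\varphi\|f\|_X$. By (6.1), we then have $0=\operatorname{Re}\langle L(i\varphi)f,f\rangle\ge(c-C\varphi)\|f\|_X^2$. ∎

### 3.3. Proof of Theorem 1.1

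Constants may depend on $\epsilon$ in this proof, but $\varphi$ and $\delta$ do not.

*Step 1: Fredholm property.* Proposition 3.1(a) and (3.4) give, for $z\in\Omega_\delta$,
$$\operatorname{Re}\,e^{i\alpha}\langle(L(i\varphi)-z)f,f\rangle\ge c\big(\|f\|_X^2+|z|\|f\|^2\big)-C\|f\|_R^2. \tag{3.5}$$
By the Lax–Milgram theorem, $L(i\varphi)-z+Ce^{-i\alpha}\mathbf 1_R:Y\to Y^*$ is invertible. Since $\mathbf 1_R$ is compact, $L(i\varphi)-z$ is Fredholm of index zero. By (3.5) it is invertible for large $|z|$. The analytic Fredholm theorem shows that its inverse is meromorphic in $\Omega_\delta$, with residues of finite rank.

*Step 2: No poles near zero.* Suppose $L(i\varphi)f_j=z_jf_j$ with $z_j\in\Omega_\delta$, $z_j\to0$ and $\|f_j\|_X=1$. By (3.5), $\|f_j\|_R\ge c$. A subsequence converges weakly in $X$ and strongly in $L^2_{\rm loc}$ to some $f\ne0$. Testing against $C_c^\infty$ gives $L(i\varphi)f=0$. The orthogonality conditions of Lemma 3.1 pass to the limit, so $f=0$, a contradiction. Thus there are finitely many poles in $\Sigma_\delta$.

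*Step 3: Continuation.* Let $f,g$ be such that $U_\zeta f$ and $U_\zeta g$ extend holomorphically to a disc about $0$ containing $i\varphi$. All elements of $\mathcal A$ have this property.

By sectoriality, points $z$ near $iy$, with $y$ large, belong to the resolvent set of every $L(\zeta)$. For such $z$, the function $\langle(L(\zeta)-z)^{-1}U_\zeta f,U_{\bar\zeta}g\rangle$ is holomorphic in $\zeta$ and constant for real $\zeta$. Therefore
$$\mathcal F_{f,g}(z)=\langle(L(i\varphi)-z)^{-1}U_{i\varphi}f,U_{-i\varphi}g\rangle, \tag{3.6}$$
and the right side is the required continuation.

The spaces $U_{\pm i\varphi}\mathcal A$ are dense in $L^2$. So the resonances are exactly the eigenvalues of $L(i\varphi)$, with their algebraic multiplicities. None lies in the upper half-plane. At a real point $\lambda$, the bound $|\mathcal F_{f,g}(z)|\le C/\operatorname{Im}z$ shows that a pole is simple. The spectral theorem identifies its residue as $-\langle\mathbf 1_{\{\lambda\}}(L)f,g\rangle$. This proves (1).

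*Step 4: Spectral type.* Let $f\in\mathcal A$. By Stone's formula, its spectral measure consists of finitely many atoms and the density $\pi^{-1}\operatorname{Im}\mathcal F_{f,f}$. This density is real analytic on $(0,\infty)$, because the real poles are simple with real residues. As $\mathcal A$ is dense, $\sigma_{\rm sc}(L)=\emptyset$. By (1) and $\dim\ker L=5$, the eigenfunctions span a finite-dimensional space.

Since $L$ commutes with rotations, each sector $H_{lm}=L^2(r^2dr)\otimes Y_l^m$ reduces $L$. Each sector is infinite-dimensional, and $\mathcal A\cap H_{lm}$ is dense in it. So it contains some $f\in\mathcal A$ whose density is not identically zero. By analyticity, that density is positive almost everywhere on $(0,\infty)$. There are infinitely many sectors, so the multiplicity is infinite almost everywhere. This proves (2). ∎

## 4. Convergence of resonances and asymptotic formula

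In this section we assume the hypotheses of Theorem 1.2. In particular $X_0=Y_0$.

### 4.1. Consistency and confinement

**Lemma 4.1.** (a) For a Schwartz function $g$ and small $\zeta$, the function $L^\epsilon(\zeta)g$ decreases rapidly, and $\|\langle v\rangle(L^\epsilon(\zeta)-L^0(\zeta))g\|\le C_g\epsilon^2$.

(b) Suppose $\epsilon_j\to0$ and $\|f_j\|_{X_{\epsilon_j}}\le C$. Then a subsequence converges in $L^2_{\rm loc}$ to some $f\in X_0$, and $\langle L^{\epsilon_j}(\zeta)f_j,g\rangle\to\langle L^0(\zeta)f,g\rangle$ for every $g\in C_c^\infty$.

*Proof.* With $\beta=e^{2\zeta}$ and $F=F[g]$,
$$L^\epsilon(\zeta)g=-e^{\gamma\zeta}\int|v-v_*|^\gamma m_*\Big[\int b^\epsilon(F'-F)\,d\sigma\Big]dv_* .$$
For $\epsilon=0$ the bracket is replaced by $4\pi\Delta_\sigma F$, where $\Delta_\sigma$ is the Laplacian on the collision sphere.

The mean of $F'$ over the circle of angle $\theta$ is $F+\tau^2\Delta_\sigma F+O(\tau^4)\|F\|_{C^4}$. The $C^4$ norm on the collision sphere decreases rapidly in $(v,v_*)$, since $|v|^2+|v_*|^2$ is constant on that sphere. As $\int b^\epsilon\tau^2d\sigma=4\pi$ and $\int b^\epsilon\tau^4d\sigma\lesssim\epsilon^2$, (a) follows.

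For (b), local compactness gives a limit $f$. Since $\mathcal V\ge\langle v\rangle^{-1}$, we may also assume weak convergence in $L^2(\langle v\rangle^{-1}dv)$. On any bounded set, $W(y)=\langle y\rangle$ for small $\epsilon$. Weak lower semicontinuity therefore shows that $f$ has finite $X_0$ norm. Radial cutoff and mollification give $f\in X_0$. The convergence of the forms follows from (a) and (2.1). ∎

Fix $\Lambda'\in(\Lambda,\Lambda_*)$. For a small constant $c_1$ put $R_\epsilon=c_1T_\epsilon$ and $R_0=\infty$. Define the confined operators
$$\tilde L^\epsilon(\zeta)=L^\epsilon(\zeta)+\Lambda'\mathbf 1_{\{|v|>R_\epsilon\}},\qquad\tilde L^\epsilon=\tilde L^\epsilon(0).$$
Thus $\tilde L^0(\zeta)=L^0(\zeta)$.

**Lemma 4.2.** There are $c_1,\zeta_0,\kappa,R>0$ such that the following hold for $|\zeta|\le\zeta_0$, $\operatorname{Re}z\le\Lambda$ and small $\epsilon\ge0$. First,
$$\operatorname{Re}\langle(\tilde L^\epsilon(\zeta)-z)f,f\rangle\ge c\|f\|_Y^2-C\|f\|_R^2. \tag{4.1}$$
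Second, if $u\in Y$ and $(\tilde L^\epsilon(\zeta)-z)u=f$, then
$$\|e^{\kappa\min(|v|^2,R_\epsilon^2)}u\|\lesssim\|u\|+\|e^{\kappa|v|^2}f\|. \tag{4.2}$$

*Proof.* We first choose $R$ and $c_1$ so that $V\ge0$ for $|v|\ge R$, and $V\ge\Lambda'$ for $R\le|v|\le R_\epsilon$. If $\gamma>-2$, then (2.7) gives, in the latter region,
$$V\gtrsim\mathcal V\gtrsim\min(R^{\gamma+2},c_1^{\gamma+2s}),$$
which is as large as we wish. If $\gamma=-2$, then $T_\epsilon=1/\epsilon$ and $V=G(y)/y+o(1)$ with $y=\epsilon^2|v|^2\le c_1^2$. The choice is then possible by (2.6).

Take $\Lambda''\in(\Lambda,\Lambda')$. Using $J\ge0$ and Lemma 2.1(c), and enlarging $R$, we get
$$\langle\tilde L^\epsilon f,f\rangle\ge\Lambda''\|f\|^2-C\|f\|_R^2 .$$
A convex combination with (2.10) gives (4.1) for $\zeta=0$. Theorem 2.1 extends it to small $\zeta$.

For (4.2), let $\Phi$ be as in Theorem 2.1, with $|\phi'|\le\kappa$ and $|\Phi-\kappa\min(|v|^2,R_\epsilon^2)|\le1$. Test the equation with $e^{2\Phi}u$ and put $\tilde u=e^\Phi u$. By (2.2) and (4.1),
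$$(c-C\kappa)\|\tilde u\|_Y^2\le C\|\tilde u\|_R^2+\|e^\Phi f\|\|\tilde u\| .$$
This proves (4.2) for small $\kappa$. If $\epsilon=0$, truncate the weight at a finite radius and let that radius tend to infinity. ∎

**Lemma 4.3.** After decreasing $\zeta_0$, the spectrum of $L^0(\zeta)$ in $\{|z|\le\Lambda\}$ consists of the eigenvalues of $L^0$. They are semisimple and have unchanged multiplicities. The corresponding eigenfunctions of $L^0(\zeta)$ are Schwartz functions. If $e$ is such an eigenfunction of $L^0$, then $U_\zeta e$ extends holomorphically to $|\zeta|<\zeta_0$.

*Proof.* By (4.1) and local compactness, the spectrum in $\{\operatorname{Re}z\le\Lambda\}$ is discrete. For small $\zeta$, the Riesz projection $\Pi(\zeta)$ of the circle $|z|=\Lambda$ is holomorphic and has constant finite rank.

Let $p$ be the monic polynomial whose simple roots are the eigenvalues of $L^0$ inside this circle. Then $p(L^0(\zeta))\Pi(\zeta)$ vanishes for real $\zeta$, hence for all $\zeta$. So the eigenvalues are fixed and semisimple, and the individual projections are holomorphic and of constant rank. Write $e=\Pi(0)f$ with $f\in\mathcal A$. Then $\Pi(\zeta)U_\zeta f$ is the extension of $U_\zeta e$.

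By (4.2), an eigenfunction $u$ of $L^0(\zeta)$ belongs to every polynomially weighted $L^2$ space. It solves
$$-\nabla\cdot(A_\beta\nabla u)+V_\beta u+K_\beta u=e^{-\gamma\zeta}\lambda u .$$
The coefficients have derivatives of polynomial growth, and $\operatorname{Re}A_\beta\gtrsim\langle v\rangle^\gamma$. The explicit formula for $K_\beta$ shows that it preserves the space of functions lying in $H^k$ with all polynomial weights. Interior elliptic estimates on unit balls have constants polynomial in $\langle v\rangle$. Induction on $k$ shows that $u$ is a Schwartz function. ∎

### 4.2. Uniform resolvent estimate

**Proposition 4.1.** There are $\varphi\in(0,\zeta_0)$ and $\delta,R>0$ such that the following holds for small $\epsilon>0$. There is a multiplier $\Theta_\epsilon$, uniformly bounded on $Y$ and equal to $1$ for $|v|\le R$, such that
$$\operatorname{Re}\langle(L^\epsilon(i\varphi)-z)f,\Theta_\epsilon f\rangle\ge c\big(\|f\|_X^2+|z|\|f\|^2\big)-C\|f\|_R^2 \tag{4.3}$$
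for all $z\in\Sigma_\delta$ with $|z|\le\Lambda$.

*Proof.* Choose fixed smooth functions $\chi_1,\chi_2$ of $|v|^2/R_\epsilon^2$ with $\chi_1^2+\chi_2^2=1$. We require $\chi_1=1$ for $|v|\le R_\epsilon/2$ and $\chi_1=0$ for $|v|\ge R_\epsilon$. Put $\Theta_\epsilon=\chi_1^2+e^{-i\alpha}\chi_2^2$. By (2.2), the left side of (4.3) equals
$$\operatorname{Re}\langle(L^\epsilon(i\varphi)-z)\chi_1f,\chi_1f\rangle+\operatorname{Re}\,e^{i\alpha}\langle(L^\epsilon(i\varphi)-z)\chi_2f,\chi_2f\rangle+O(R_\epsilon^{-2})\|f\|_X^2 .$$
The first term is bounded below by (4.1), since the confining potential vanishes on the support of $\chi_1$.

For the second term we use Proposition 3.1(b). If $\gamma>-2$, then $\epsilon R_\epsilon\to\infty$ and $s<|\gamma|/2$, so by (2.6) a large fixed $t_0$ is admissible. If $\gamma=-2$, then $t_0=c_1/2$ is admissible, again by (2.6). With $\varphi,\delta$ chosen as after (3.4), the second term is at least $c(\|\chi_2f\|_X^2+|z|\|\chi_2f\|^2)$.

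Finally $\|f\|_X\lesssim\|\chi_1f\|_X+\|\chi_2f\|_X$ by Theorem 2.1. The error term is absorbed for small $\epsilon$. ∎

**Proposition 4.2.** Let $H_\epsilon$, for $\epsilon\ge0$, be either the family $L^\epsilon(i\varphi)$ or the family $\tilde L^\epsilon$. Put $\mathcal R_\epsilon(z)=(H_\epsilon-z)^{-1}$ and $\mathcal O=\Sigma_\delta\cap\{|z|\le\Lambda\}$.

(a) On a compact subset of $\mathcal O\setminus\sigma(L^0)$, the resolvents $\mathcal R_\epsilon(z)$ exist and are uniformly bounded for small $\epsilon$. They converge weakly to $\mathcal R_0(z)$, uniformly in $z$.

(b) Let $\Gamma$ bound a disc in $\mathcal O$ and avoid $\sigma(L^0)$. Then the Riesz projections of $H_\epsilon$ for $\Gamma$ converge in norm to that of $H_0$.

*Proof.* The operators $H_\epsilon-z$ are Fredholm of index zero, by Section 3.3 and (4.1). By (4.1) or (4.3), on compact subsets of $\mathcal O$ we have
$$\|u\|_Y\lesssim\|(H_\epsilon-z)u\|+\|u\|_R .$$
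The same estimates show that, for a large constant $C$, the operators
$$\mathcal S_\epsilon(z)=(H_\epsilon+C\mathbf 1_R-z)^{-1}:L^2\to Y$$
exist, and are holomorphic and uniformly bounded there.

Suppose the uniform bound in (a) fails. Then there are $\epsilon_j\to0$, $z_j\to z$ and $\|u_j\|_Y=1$ with $(H_{\epsilon_j}-z_j)u_j\to0$ in $L^2$. Hence $\|u_j\|_R\ge c$. Lemma 4.1 produces a nonzero element of $\ker(H_0-z)$, contrary to Lemma 4.3. So $\mathcal R_\epsilon:L^2\to Y$ is uniformly bounded.

Now let $g_j\rightharpoonup g$ in $L^2$ and $z_j\to z$. Lemma 4.1 and uniqueness give $\mathcal R_{\epsilon_j}(z_j)g_j\to\mathcal R_0(z)g$ in $L^2_{\rm loc}$. The sequence $\mathcal R_0(z_j)g_j$ has the same limit, by compactness. Consequently
$$\|\mathbf 1_{R'}(\mathcal R_\epsilon(z)-\mathcal R_0(z))\|\to0$$
for every radius $R'$, uniformly in $z$. This proves (a).

The same argument applies to $\mathcal S_\epsilon$. By (2.1), $\mathcal S_\epsilon$ equals its transpose, so $\mathcal S_\epsilon\mathbf 1_R\to\mathcal S_0\mathbf 1_R$ in norm as well. Finally,
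$$\mathcal R_\epsilon=\mathcal S_\epsilon+C(\mathcal S_\epsilon\mathbf 1_R)(\mathbf 1_R\mathcal R_\epsilon).$$
The first term has zero integral over $\Gamma$, and the second converges in norm. This proves (b). ∎

### 4.3. Proof of Theorem 1.2(1)

There is a fixed neighbourhood of $0$ that contains no resonance in $\Sigma_\delta$ for small $\epsilon$. Otherwise we repeat Step 2 of Section 3.3 with $\epsilon_j\to0$, using (4.3) and Lemma 4.1. This gives a nonzero $f\in X_0$ that contradicts Lemma 3.1.

By Proposition 4.2(a), all resonances in $\mathcal O$ therefore tend to positive eigenvalues of $L^0$. Let $\lambda$ be one of these, with multiplicity $m_0$. Let $\Gamma$ be a small circle centred at $\lambda$, and let $\Pi_\epsilon$ be the Riesz projection of $L^\epsilon(i\varphi)$ for $\Gamma$. Since $\|\Pi_\epsilon-\Pi_0\|\to0$, the rank of $\Pi_\epsilon$ is $m_0$. Moreover $\Pi_\epsilon:\operatorname{Ran}\Pi_0\to\operatorname{Ran}\Pi_\epsilon$ has a uniformly bounded inverse.

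For $u\in\operatorname{Ran}\Pi_0$, Lemmas 4.3 and 4.1(a) give
$$\|(L^\epsilon(i\varphi)-\lambda)\Pi_\epsilon u\|=\|\Pi_\epsilon(L^\epsilon(i\varphi)-L^0(i\varphi))u\|\lesssim\epsilon^2\|u\| .$$
Thus the restriction $N_\epsilon$ of $L^\epsilon(i\varphi)$ to $\operatorname{Ran}\Pi_\epsilon$ satisfies $\|N_\epsilon-\lambda\|\lesssim\epsilon^2$. Its eigenvalues are the $m_0$ resonances near $\lambda$. ∎

## 5. Width of resonances and embedded eigenvalues

Throughout the proof of Theorem 1.2 put $d_\epsilon=e^{-\kappa R_\epsilon^2}=e^{-\kappa c_1^2T_\epsilon^2}$.

### 5.1. Proof of Theorem 1.2(2)

Keep the notation of Section 4.3. Let $I$ be the real diameter of $\Gamma$. Let $e_1,\dots,e_{m_0}$ be an orthonormal basis of $\ker(L^0-\lambda)$. For $t\ge0$ define the matrices
$$P_{jk}(t)=\langle e^{-itL^\epsilon}\mathbf 1_I(L^\epsilon)e_j,e_k\rangle,\qquad P'_{jk}(t)=\langle e^{-itN_\epsilon}\Pi_\epsilon U_{i\varphi}e_j,U_{-i\varphi}e_k\rangle .$$

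*Step 1: $P-P'\to0$ uniformly in $t\ge0$.* By Lemma 4.3, formula (3.6) applies to the $e_j$. Hence
$$P'_{jk}(t)=-\frac1{2\pi i}\oint_\Gamma e^{-itz}\mathcal F_{e_j,e_k}(z)\,dz .$$
The same formula gives $P_{jk}(t)$ if the continuation is replaced by $\langle(L^\epsilon-z)^{-1}e_j,e_k\rangle$. Fubini's theorem applies here, because the spectral measures have bounded densities near the endpoints of $I$.

The two integrands agree on the upper half of $\Gamma$. On the lower half we have $|e^{-itz}|\le1$, and the true resolvent element equals $\overline{\mathcal F_{e_k,e_j}(\bar z)}$. By Proposition 4.2(a), both this function and $\mathcal F_{e_j,e_k}(z)$ converge uniformly to $\delta_{jk}/(\lambda-z)$. This proves the claim.

At $t=0$ we have $P'(0)\to\mathrm{Id}$, so $\mathbf 1_I(L^\epsilon)e_j\to e_j$. Also $\det P'(t)=e^{-it\operatorname{tr}N_\epsilon}\det P'(0)$, since $N_\epsilon$ acts on a space of dimension $m_0$. The matrices $P(t)$ are uniformly bounded, and therefore
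$$|\det P(t)|=\exp\Big(-t\sum|\operatorname{Im}z_j|\Big)+o(1)\quad\text{uniformly in }t\ge0. \tag{5.1}$$
The sum runs over the resonances inside $\Gamma$.

*Step 2: Comparison with the confined operator.* Let $\tilde\Pi=\mathbf 1_I(\tilde L^\epsilon)$. By Proposition 4.2(b), it has rank $m_0$ and $\tilde\Pi e_j\to e_j$. Applying (4.2) to an orthonormal basis of eigenfunctions in its range gives $\|(L^\epsilon-\tilde L^\epsilon)\tilde\Pi\|\lesssim d_\epsilon$. By Duhamel's formula,
$$P_{jk}(t)=\langle e^{-it\tilde L^\epsilon}\tilde\Pi e_j,\tilde\Pi e_k\rangle+O(td_\epsilon)+o(1).$$
The operator $e^{-it\tilde L^\epsilon}$ is unitary on $\operatorname{Ran}\tilde\Pi$. So the first matrix on the right has a determinant of modulus $1+o(1)$.

Take $t=\eta/d_\epsilon$, with $\eta>0$ small and fixed. Then $|\det P(t)|\ge\frac34$ for small $\epsilon$. By (5.1),
$$\sum|\operatorname{Im}z_j|\le\eta^{-1}(\log2)\,d_\epsilon .$$
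This proves (2). ∎

### 5.2. Proof of Theorem 1.2(3)

Let $x\in I_0$ and $u=(\tilde L^\epsilon-x)^{-1}f$. By Proposition 4.2(a) and (4.2), $\|u\|\le C$ and $\|(L^\epsilon-x)u-f\|\le Cd_\epsilon$. It follows that
$$\|\mathbf 1_{[x-d_\epsilon,x+d_\epsilon]}(L^\epsilon)f\|^2\le Cd_\epsilon^2 .$$
By (3.6) and Proposition 4.2(a), $\mathcal F_{f,f}$ is holomorphic and uniformly bounded in a fixed complex neighbourhood of $I_0$. So the spectral density is uniformly Lipschitz near $I_0$. Its mean over $[x-d_\epsilon,x+d_\epsilon]$ is at most $Cd_\epsilon$, and hence so is its value at $x$. ∎

### 5.3. Proof of Theorem 1.3

Fix $\epsilon_1\in(0,1/\sqrt2)$, and take $\varphi,\delta$ from Section 3.3. Let $n(\epsilon)$ be the number of positive eigenvalues of $L^\epsilon$. It suffices to show that $n$ is constant on a punctured neighbourhood of $\epsilon_1$, since the theorem then follows by connectedness.

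*Step 1: Analyticity in $\epsilon$.* Let $\mathcal E_\beta^{[\tau]}$ be the form in which $b^\epsilon d\sigma$ is replaced by the uniform probability measure on the circle $\sin(\theta/2)=\tau$. Then
$$\mathcal E_\beta^\epsilon=(\epsilon/\epsilon_1)^{2s-2}\mathcal E_\beta^{\epsilon_1}+8\pi(1-s)\epsilon^{2s-2}\int_{\epsilon_1}^\epsilon\tau^{-1-2s}\mathcal E_\beta^{[\tau]}d\tau .$$
The two gain terms are exchanged by $\theta\mapsto\pi-\theta$. By (6.4), $\mathcal E^{[\tau]}_\beta$ is therefore the sum of multiplication by $|\cdot|^\gamma*\mu_\beta$ and the kernel
$$|v-x|^\gamma\Big[m(v)m(x)-\sum_{\vartheta\in\{\theta,\pi-\theta\}}\cos^{-3-\gamma}\tfrac\vartheta2\ \operatorname{mean}_u\,m(v+u)m(x+u)\Big].$$
The mean is over $u\perp v-x$ with $|u|=|v-x|\tan\frac\vartheta2$.

For $\tau=\epsilon_1$, the Gaussian exponents have real part at most $-c(|v|^2+|x|^2)$, with $c$ depending on $\epsilon_1$. A complex change of $\tau$ alters them by $O(|\tau-\epsilon_1|)(|v|^2+|x|^2)$. Hence $\epsilon\mapsto L^\epsilon(i\varphi)$ extends holomorphically near $\epsilon_1$, with values in the bounded operators $X_{\epsilon_1}\to X_{\epsilon_1}^*$.

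*Step 2: Counting real roots.* By Step 1, (3.5) holds uniformly for $\epsilon$ near $\epsilon_1$. The argument of Step 2 in Section 3.3 applies along sequences $\epsilon_j\to\epsilon_1$. So the positive eigenvalues stay in a compact subset of $(0,\infty)$. By norm continuity, they lie in small discs in $\Sigma_\delta$ around those of $L^{\epsilon_1}$.

The eigenvalues of $L^\epsilon(i\varphi)$ in these discs are the roots of a monic polynomial $p(\epsilon,z)$ with coefficients holomorphic in $\epsilon$ [13, Chapter VII]. If its degree is zero, there is nothing to prove. Otherwise put $p^*(\epsilon,z)=\overline{p(\bar\epsilon,\bar z)}$.

For real $\epsilon$, all roots of $p$ satisfy $\operatorname{Im}z\le0$. The common roots of $p$ and $p^*$ are thus exactly the real ones. By Theorem 1.1(1),
$$n(\epsilon)=\deg\gcd(p,p^*)=2\deg p-\operatorname{rank}\operatorname{Syl}(p,p^*),$$
where $\operatorname{Syl}$ is the Sylvester matrix. Its entries are holomorphic in $\epsilon$, so its rank is constant on a punctured neighbourhood of $\epsilon_1$. ∎

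## 6. Appendix

Let $\mathbb P$ be the orthogonal projection onto the five-dimensional kernel.

**Proposition 6.1** ([8, Theorem 2.2 and Corollary 3.1], numbered as in the arXiv version). Let $\omega=(1-s)\mathbf 1_{[0,1]}$, $-3<\gamma\le0$, $\frac12<s<1$ and $\gamma+2s>-1$. There is $\epsilon_*>0$ such that, uniformly for $0<\epsilon\le\epsilon_*$,
$$\langle L^\epsilon f,f\rangle\gtrsim\|f-\mathbb Pf\|_X^2,\qquad\int B^\epsilon\mu_*^{1/2}|f'-f|^2\,d\sigma dvdv_*\lesssim\|f\|_X^2 .$$

**Proposition 6.2** (Guo [10]). For $-3\le\gamma<0$ and $\epsilon=0$,
$$\|f\|_X^2\asymp\int\big(A_1\nabla f\cdot\nabla\bar f+\langle v\rangle^{\gamma+2}|f|^2\big)dv,\qquad\langle L^0f,f\rangle\gtrsim\|f-\mathbb Pf\|_X^2 .$$

These results imply, for all kernels and all $\epsilon$ considered here,
$$\mathcal E(f)\gtrsim\|f-\mathbb Pf\|_X^2, \tag{6.1}$$
$$\iint\bar k\,|f'-f|^2dvdv'\lesssim\|f\|_X^2\qquad(\epsilon>0). \tag{6.2}$$

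For (6.1), choose $x_0\le\min(\epsilon_*,1)$ with $\omega\ge\omega(0)/2$ on $[0,x_0]$. Then $b^\epsilon$ dominates a fixed multiple of the kernel of Proposition 6.1 with parameter $x_0\epsilon$. The form is monotone in the kernel, and the norms for $\epsilon$ and $x_0\epsilon$ are equivalent.

For (6.2), use $m_*m_*'\lesssim\mu_*^{1/2}+\mu_*'^{1/2}$ when $\beta=\frac12$, together with the collision symmetry. If $\epsilon>\epsilon_*$, the additional angles $\tau>\epsilon_*$ contribute at most $C\|\langle v\rangle^{\gamma/2}f\|^2$.

Finally we recall Carleman's change of variables [6]. Fix $v$ and put $u=v'-v$ and $y=v_*'-v$. Then $y\perp u$, $v_*=v+u+y$ and $\tau=|u|/r$, where $r^2=|u|^2+|y|^2$. We have
$$d\sigma\,dv_*=\frac{4}{|u|\,r}\,du\,dy,\qquad u\in\mathbb R^3,\ y\in u^\perp. \tag{6.3}$$
The same formula holds with the roles of $u$ and $y$ exchanged. Put $x=v_*'$ and use polar coordinates for $u\in(x-v)^\perp$, with $|u|=|x-v|\tan\frac\theta2$. This gives the identity behind the cancellation lemma of [3]:
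$$|v-v_*|^\gamma\,d\sigma\,dv_*=|v-x|^\gamma\cos^{-3-\gamma}\tfrac\theta2\;d\sigma\,dx. \tag{6.4}$$
On the right, $d\sigma$ is $\sin\theta\,d\theta$ times the angular measure of $u$.
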